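\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\arabic*),font=\upshape}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\Kc}{\mathbb{K}}
\newcommand{\KK}{K\!K}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\sP}{\mathsf{P}}
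\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\til}[1]{\widetilde{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\bary}{bar}

\title{Localised representatives and dual Dirac elements \\ for CAT(0) complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Kasparov and Skandalis constructed dual Dirac elements for actions on Euclidean buildings, and for proper actions on bolic spaces of bounded geometry.
We construct a dual Dirac element for every action of a countable group on a CAT(0) polyhedral complex with finitely many shapes. The complex need not be locally finite, and the action need not be proper.
It follows that the group has a $\gamma$-element as soon as the cell stabilisers have one.
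In particular, the fundamental group of a finite non-positively curved complex of groups with $\gamma$-elements has split injective Baum-Connes assembly maps for all coefficients, and satisfies the Novikov conjecture.
The dual Dirac element is given by a localised representative in the sense of Higson and van den Dungen, whose terms are built from geodesic contractions with independently chosen speeds.
To compensate for the lack of local compactness, we show that every complete CAT(0) space admits a non-linear analogue of a quasi-central approximate unit.

\vspace{\baselineskip}
\noindent
\emph{Keywords}: Equivariant $\KK$-theory; the Novikov conjecture; complexes of groups.

\noindent
\emph{Mathematics Subject Classification 2020}: 19K35, 46L80, 20F67.
\end{abstract}

\section{Introduction}

Let $G$ be a countable group, and let $B$ be a separable $G$-$C^*$-algebra.
The Baum-Connes assembly map \cite{BCH94}
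\[
\mu_B \colon K_*^{\mathrm{top}}(G;B) \to K_*(B\rtimes_r G)
\]
relates the $K$-homology of proper $G$-spaces to the $K$-theory of the reduced crossed product.
Injectivity of $\mu_\C$ implies the Novikov conjecture on the homotopy invariance of higher signatures.
The standard route to injectivity is Kasparov's Dirac-dual Dirac method, which produces a \emph{$\gamma$-element} for $G$ and thereby splits $\mu_B$ for every $B$.
Meyer and Nest \cite{MN06} showed that the Dirac element always exists, so the whole difficulty lies in the dual Dirac element.
Some hypothesis on $G$ is to be expected, since a group for which $\mu_\C$ is not injective has recently been announced \cite{Ope26}.

The classical source of dual Dirac elements is non-positive curvature.
Kasparov \cite{Kas88} treated Hadamard manifolds, using Clifford multiplication by the direction towards a base point.
Kasparov and Skandalis \cite{KS91} associated a Dirac element to any finite-dimensional simplicial complex, and found a dual Dirac element in the case of Euclidean buildings.
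They later obtained a $\gamma$-element for groups acting \emph{properly} on weakly bolic, weakly geodesic spaces of \emph{bounded coarse geometry} \cite{KS03}, which include the CAT(0) spaces of bounded geometry.
We refer to \cite[\S8]{Val26} for a recent survey.

However, the natural action of a group on a CAT(0) complex often has infinite stabilisers.
The main example is the fundamental group of a non-positively curved complex of groups \cite{BH99}, for which the complex is locally infinite whenever one local group has infinite index in another.
This leads to the \emph{combination problem}: does the fundamental group have a $\gamma$-element if all the local groups do?
For graphs of groups, the $\KK$-theory of the action is well understood \cite{JV84,Pim86,Tu99}.
In higher dimensions, the available methods require additional structure, such as the apartments of a building \cite{KS91} or the walls of a cube complex \cite{HK01,BGHN21}.
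Bell \cite{Bel05} proved a combination theorem for property A, provided that the complex has finite asymptotic dimension.
Martin \cite{Mar14} combined boundaries of the local groups into an $E\mathcal{Z}$-structure, under acylindricity and further dynamical hypotheses.
To our knowledge the general problem has remained open, even for triangles of amenable groups.

In this article we solve the combination problem.
We prove that \emph{a countable group acting on a CAT(0) polyhedral complex with finitely many shapes has a $\gamma$-element, provided that the cell stabilisers have one} (Corollary \ref{coro:complexes}).
For such complexes, this goes beyond \cite{KS91,KS03} in two respects:
\begin{enumerate}[label=(\Roman*)]
\item \label{item:geometry}
the complex is not required to be a building, to have bounded geometry, or to be locally finite;
\item \label{item:action}
the action is not required to be proper, cocompact, or acylindrical.
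\end{enumerate}
The theorem holds more generally for complete CAT(0) spaces with a \emph{uniform cover} (Definition \ref{defn:cover}).

A simple example shows why Kasparov's formula cannot be used directly.
Let $T$ be a tree with a vertex $w$ of infinite valence, and consider the base points $o=(0,w)$ and $o'=(1,w)$ in $\R\times T$.
The directions from a point $p$ towards $o$ and $o'$ become close when $d(o,p)$ is large.
But each of the infinitely many strips adjacent to $\R\times\{w\}$ contains a point at distance $1$ from $o$ where these directions make the same non-zero angle.
Hence a change of base point is not a compact perturbation.

Our remedy is the \emph{localised representative}, which goes back to Higson \cite{Hig89} and was developed in the abstract setting by van den Dungen \cite{Dun20}.
This is an operator of the form
\begin{equation}
\label{eq:intro}
\til F = \sum_{k=0}^\infty \chi_k F_k \chi_k ,
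\end{equation}
where $\{\chi_k^2\}$ is the partition of unity obtained from an almost idempotent approximate unit.
The point made in \cite{Dun20} is that every term may be rescaled by its own parameter $\alpha_k$; there, this turns local lower bounds into a uniform one.
Here $\alpha_k$ will be the speed at which the CAT(0) space is contracted towards a base point, and $F_k$ will describe the fixed points of this contraction.
For $g\in G$, the error $g(F_k)-F_k$ need not be compact, but its norm is small when $\alpha_k$ is small.
In \eqref{eq:intro}, the factors $\chi_k$ make each error compact, and choosing $\alpha_k\to0$ makes the sum of the errors converge in norm.

The article is organised as follows.
Section \ref{sec:prelim} contains background on dual Dirac morphisms and CAT(0) spaces.
In Section \ref{sec:localised} we adapt the localised representative to families of Fredholm operators which are asymptotically invariant.
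That asymptotically equivariant data determine classes in equivariant $\KK$-theory is known in another form from Thomsen's work \cite{Tho99}; formula \eqref{eq:intro} gives us a Kasparov module and the required homotopies at the same time.

For $F_k$ to be Fredholm, the contraction must have a relatively compact image, and in Section \ref{sec:maps} we show that this can be arranged without destroying asymptotic equivariance.
The main step (Proposition \ref{prop:approx_unit}) is a non-linear counterpart of Arveson's quasi-central approximate units \cite{Arv77}, valid in any complete CAT(0) space.
The use of geodesic contractions to make errors small is classical, see for instance \cite{HR95}.

In Section \ref{sec:fixed} we attach a Fredholm operator to each compact self-map of the space.
The $C^*$-algebra on which it is defined is a variant of the one in \cite{KS91}, and our formulas follow the description of its duality and of Lefschetz classes by Emerson and Meyer \cite{EM06,EM09}.
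What we need from them is uniform continuity in the absence of local finiteness, so we give complete proofs.
Finally, in Section \ref{sec:dual_Dirac} we construct the dual Dirac element (Theorem \ref{thm:dual_Dirac}), which requires no hypothesis on the stabilisers, and we deduce the combination theorem (Theorem \ref{thm:permanence}).

\subsection{Notation}

Throughout, $G$ is a countable discrete group, and $G$-algebras are separable and trivially graded $G$-$C^*$-algebras.
Tensor products of $C^*$-algebras are minimal.
We write $\circ$ for the Kasparov product, viewed as composition in the category $\KK^G$, and $\otimes$ for the exterior product.

For a Hilbert $B$-module $E$, the adjointable and the compact operators are denoted by $\End_B(E)$ and $\End_B^0(E)$, and the induced action of $g\in G$ on an operator $T$ by $g(T)$.
Approximate units are even, positive, increasing and contractive.
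An approximate unit $\{u_k\}_{k\in\N}$ is \emph{almost idempotent} if $u_{k+1}u_k=u_k$ for all $k$.
The closed ball of radius $L$ around $o$ is denoted by $\bar B(o,L)$.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Dirac and dual Dirac morphisms}

We use the description of the assembly map in the triangulated category $\KK^G$.
A morphism is a \emph{weak equivalence} if it is invertible in $\KK^H$ for every finite subgroup $H\subset G$.
Let $\CC$ be the class of $G$-algebras which are zero in $\KK^H$ for every finite $H$, and let $\CI$ be the localising subcategory generated by the algebras induced from finite subgroups.

\begin{thm}[{\cite[\S\S2--5 and \S10]{MN06}}]
\label{thm:MN}
\leavevmode
\begin{enumerate}
\item \label{item:MN_Dirac}
There is a weak equivalence $\sD\in\KK^G(\sP,\C)$ with $\sP\in\CI$, whose cone $\sN$ lies in $\CC$.
The assembly map $\mu_B$ is naturally isomorphic to the map
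$K_*((\sP\otimes B)\rtimes_rG)\to K_*(B\rtimes_rG)$ induced by $\sD\otimes1_B$.
\item \label{item:MN_ideals}
Both $\CC$ and $\CI$ are preserved by tensor products with arbitrary $G$-algebras, and by restriction to subgroups.
For $P\in\CI$ and $N\in\CC$ we have $P\otimes N\cong0$. Hence $1_P\otimes f$ is invertible for every weak equivalence $f$.
\item \label{item:MN_induction}
For a subgroup $H\subset G$, an $H$-algebra $B$, and a $G$-algebra $B'$, we have
\[
\KK^G_*(\Ind_H^GB,B') \cong \KK^H_*(B,B') , \qquad (\Ind_H^GB)\otimes B' \cong \Ind_H^G(B\otimes B') ,
\]
and $(\Ind_H^GB)\rtimes_rG$ is Morita equivalent to $B\rtimes_rH$.
\item \label{item:MN_exact}
Countable direct sums are coproducts in $\KK^G$, and an extension with an equivariant, completely positive, contractive section gives an exact triangle.
\end{enumerate}
\end{thm}

\begin{defn}[{\cite[\S8]{MN06}}]
We say that $G$ \emph{has a $\gamma$-element} if $\sD$ has a left inverse in $\KK^G(\C,\sP)$. Such a left inverse is called a \emph{dual Dirac morphism}.
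\end{defn}

If $G$ has a $\gamma$-element, then $\mu_B$ is split injective for every $B$ by \ref{item:MN_Dirac}, and every subgroup has a $\gamma$-element by \ref{item:MN_ideals}.
A $\gamma$-element in the classical sense, factoring through a proper algebra, is also one in the above sense \cite[\S8]{MN06}.
Examples are given by the a-T-menable groups \cite{HK01}, and more generally by all groups which embed coarsely into a Hilbert space \cite{Tu05}, such as linear groups \cite{GHW05}.

\begin{lem}[{cf.\ \cite[\S8]{MN06}}]
\label{lem:orthogonal}
If $G$ has a $\gamma$-element, then $\KK^G_*(N,P)=0$ for all $N\in\CC$ and $P\in\CI$.
\end{lem}
\begin{proof}
Let $\omega$ be a left inverse of $\sD$. Since $\sD\otimes1_P$ is invertible, so is $\omega\otimes1_P$.
For $f\in\KK^G_*(N,P)$, the morphism $(\omega\otimes1_P)\circ f=(1_\sP\otimes f)\circ(\omega\otimes1_N)$ factors through $\sP\otimes N\cong0$. Thus $f=0$.
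\end{proof}

\subsection{CAT(0) spaces}

Let $X$ be a non-empty complete CAT(0) space.
For $\lambda\in[0,1]$, let $[x,y]_\lambda$ be the point on the geodesic from $x$ to $y$ at distance $\lambda d(x,y)$ from $x$.
We have the inequalities \cite[\S2]{Stu03}
\begin{align}
\label{eq:CN}
d(p,[x,y]_\lambda)^2 &\leq (1-\lambda)d(p,x)^2+\lambda d(p,y)^2-\lambda(1-\lambda)d(x,y)^2 , \\
\label{eq:convex}
d([x,y]_\lambda,[x',y']_\lambda) &\leq (1-\lambda)d(x,x')+\lambda d(y,y') .
\end{align}
The nearest-point projection onto a non-empty closed convex subset is $1$-Lipschitz, and every non-empty bounded subset has a unique circumcentre \cite[II.2.4 and II.2.7]{BH99}.
In particular, a finite group of isometries has a fixed point.

A finitely supported probability measure $\nu$ has a \emph{barycentre} $\bary(\nu)$, which is the unique minimiser of $x\mapsto\int d(x,y)^2d\nu(y)$. The barycentre map commutes with isometries.
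By \cite[Theorem 6.3]{Stu03}, for any coupling $\pi$ of $\nu$ and $\nu'$ we have
\begin{equation}
\label{eq:bar}
d(\bary(\nu),\bary(\nu')) \leq \int d(y,y')\,d\pi(y,y') .
\end{equation}
Consequently $d(x,\bary(\nu))\leq\int d(x,y)d\nu(y)$, and $\bary$ is continuous on the simplex of probability measures on any fixed finite set.

\subsection{Uniform covers}

\begin{defn}
\label{defn:cover}
Let $G$ act on $X$ by isometries.
A \emph{uniform cover} is a $G$-invariant collection $\mU$ of subsets of $X$, for which there exist $r,R>0$ and $m\in\N$ such that
\begin{enumerate}
\item each member of $\mU$ has diameter at most $R$;
\item each point lies in at most $m$ members of $\mU$;
\item each open ball of radius $r$ is contained in a member of $\mU$.
\end{enumerate}
\end{defn}

By a \emph{polyhedral complex} we mean a connected, piecewise Euclidean or piecewise hyperbolic complex with its length metric \cite[Chapter I.7]{BH99}.
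It has \emph{finitely many shapes} if its cells fall into finitely many isometry classes, and it is then complete.
Actions on such complexes are always by cellular isometries.
The condition on the shapes is automatic if there are finitely many orbits of cells.

\begin{lem}
\label{lem:polyhedral}
Every action on a polyhedral complex with finitely many shapes admits a uniform cover.
\end{lem}
\begin{proof}
After two barycentric subdivisions, we have a simplicial complex with finitely many shapes \cite[I.7.49]{BH99}, say of dimension $m-1$.
Let $\mU$ consist of the open stars of the vertices. Conditions (1) and (2) are clear.
The barycentric coordinates are Lipschitz on each simplex, with a common constant $\Lambda$, and therefore they are $\Lambda$-Lipschitz for the length metric.
Every point has a coordinate which is at least $1/m$, so (3) holds with $r=1/(m\Lambda)$.
\end{proof}

It will be convenient to replace a uniform cover by a `coloured' partition of unity.

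\begin{assumption}
\label{ass:partition}
The group $G$ acts by isometries on a non-empty complete CAT(0) space $X$.
We are given an even integer $n\geq2$, countable (possibly empty) $G$-sets $V_0,\ldots,V_n$ with disjoint union $V$, functions $f_v\colon X\to[0,1]$ and points $x_v\in X$ for $v\in V$, and constants $\Lambda,R>0$, such that:
\begin{enumerate}[label=(P\arabic*)]
\item \label{P:equiv} $f_{gv}(gx)=f_v(x)$ and $x_{gv}=gx_v$;
\item \label{P:colour} $\sum_vf_v=1$, and $f_vf_w=0$ for distinct $v,w$ in the same set $V_i$;
\item \label{P:Lip} each $f_v$ is $\Lambda$-Lipschitz;
\item \label{P:bounded} if $f_v(x)>0$, then $d(x,x_v)\leq R$.
\end{enumerate}
\end{assumption}

\begin{lem}
\label{lem:partition}
If an isometric action of $G$ on a non-empty complete CAT(0) space $X$ admits a uniform cover, then Assumption \ref{ass:partition} can be satisfied on a non-empty closed convex invariant subset $X'\subset X$.
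\end{lem}
\begin{proof}
Let $X'$ be the closed convex hull of an orbit. It is separable, being the closure of the countable set obtained from the orbit by repeatedly adding midpoints.
For $U\in\mU$ we put $\psi_U(x):=\min\{r,d(x,X\setminus U)\}$, so that $\max_U\psi_U=r$.
For a non-empty finite subset $v\subset\mU$ we define
\[
f_v := \frac1r \max\Big\{ 0 ,\ \min_{U\in v}\psi_U-\sup_{U\notin v}\psi_U \Big\} ,
\]
where an empty supremum is $0$. This function is $(2/r)$-Lipschitz, and it vanishes outside each $U\in v$.

Fix $x$, and list the numbers $\psi_U(x)$ in decreasing order; at most $m$ of them are non-zero.
If $f_v(x)>0$ and $v$ has $j$ elements, then $v$ indexes the first $j$ numbers in this list, and $rf_v(x)$ is the gap between the $j$-th number and the next.
Hence there is at most one such $v$ for each $j$, we have $j\leq m$, and $\sum_vf_v(x)=1$.

Choose an even $n\geq\max\{2,m-1\}$, and let $V_i$ consist of the sets $v$ with $i+1$ elements for which $f_v$ does not vanish identically on $X'$.
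For $v\in V_i$, the sets $\{x\in X':f_v(x)>0\}$ are disjoint, non-empty and open in $X'$, so $V_i$ is countable.
They have diameter at most $R$, and we let $x_v\in X'$ be their circumcentres.
\end{proof}

\section{Localised representatives}
\label{sec:localised}

In this section we turn an asymptotically invariant family of Fredholm operators into an equivariant Kasparov module.
We include a parameter space, which will later provide homotopies for all stabilisers simultaneously.

\begin{assumption}
\label{ass:family}
Let $B$ be a $G$-algebra, let $E$ be a countably generated, graded, $G$-equivariant Hilbert $B$-module, and let $Z$ be a second countable, locally compact, Hausdorff $G$-space.
We consider a norm-continuous map $F\colon[1,\infty)\times Z\to\End_B(E)$, with values in the odd self-adjoint contractions, such that:
\begin{enumerate}
\item $1-F(s,z)^2$ is compact for all $s$ and $z$;
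\item for each $g\in G$, we have $\|g(F(s,z))-F(s,gz)\|\to0$ as $s\to\infty$, uniformly for $z$ in compact subsets of $Z$.
\end{enumerate}
\end{assumption}

Given an almost idempotent approximate unit $\{u_k\}$ for $\End_B^0(E)$, we write as in \cite[\S4.2]{Dun20}
\[
\chi_0 := u_0^{\frac12} , \qquad \chi_k := (u_k-u_{k-1})^{\frac12} \quad (k>0) .
\]
Then $\sum_k\chi_k^2=1$ strictly, and $\chi_j\chi_k=0$ whenever $|j-k|\geq2$ \cite[Lemma 4.7]{Dun20}.

\begin{lem}
\label{lem:choices}
There exist a sequence $1=s_0\leq s_1\leq\cdots$ tending to infinity, and an almost idempotent approximate unit for $\End_B^0(E)$, with the following properties.
Write $F_k(z):=F(s_k,z)$, and let $C\subset Z$ be compact and $g\in G$.
\begin{enumerate}
\item \label{item:slow}
We have $\sup_{z\in C}\|F_{k+1}(z)-F_k(z)\|\to0$.
\item \label{item:quasi}
For all sufficiently large $k$, all $z\in C$, and all $j\leq k+1$, we have
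\[
\|[\chi_k,F_j(z)]\|\leq2^{-k} , \qquad \|g(\chi_k)-\chi_k\|\leq2^{-k} , \qquad \|\chi_k(1-F_k(z)^2)\|\leq2^{-k} .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Choose increasing sequences of finite sets $S_k\subset G$ and compact sets $C_k\subset Z$, such that the $S_k$ exhaust $G$ and the interiors of the $C_k$ exhaust $Z$.
Subdivide each interval $[m,m+1]$ so finely that, for $z\in C_m$, the values of $F(\cdot,z)$ at consecutive division points differ by at most $1/m$.
Listing the division points in order gives \ref{item:slow}.

Let $a$ be an even, strictly positive contraction in $\End_B^0(E)$.
For $l\geq1$ put $w_l:=\varphi_l(a)$, where $\varphi_l$ is $0$ on $[0,\frac1{l+1}]$, is $1$ on $[\frac1l,\infty)$, and is linear in between.
Then $\{w_l\}$ is an approximate unit with $w_{l'}w_l=w_l$ for $l'>l$.
We now use the convexity argument of \cite{Arv77}.
For $T\in\End_B(E)$ and $g\in G$, the bounded sequences $[w_l,T]$ and $g(w_l)-w_l$ in $\End_B^0(E)$ tend to zero strictly, and hence weakly.
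By the Hahn-Banach theorem, finitely many such sequences can simultaneously be made small in norm by a convex combination of any tail of $\{w_l\}$.
Using finite nets, we may also let $T$ range over a norm-compact set.

Given numbers $\epsilon_k>0$, we can therefore choose $u_k$ recursively, as a convex combination of elements $w_l$ whose indices exceed all those used before, such that
\[
\|[u_k,F_j(z)]\|\leq\epsilon_k , \qquad \|g(u_k)-u_k\|\leq\epsilon_k , \qquad \|(1-u_k)(1-F_{k+1}(z)^2)\|\leq\epsilon_k
\]
for all $j\leq k+2$, $z\in C_{k+1}$, and $g\in S_{k+1}$.
This is an almost idempotent approximate unit.
The square root is a uniform limit of polynomials on $[0,1]$, so the first two estimates in \ref{item:quasi} hold if $\epsilon_k$ decreases fast enough.
So does the third, because $\|\chi_kT\|^2\leq\|T^*(1-u_{k-1})T\|$ for every $T$.
\end{proof}

\begin{defn}[{cf.\ \cite[Definition 4.8]{Dun20}}]
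With the choices of Lemma \ref{lem:choices}, the \emph{localised representative} of $F$ is the family
\[
\til F(z) := \sum_{k=0}^\infty \chi_kF(s_k,z)\chi_k , \qquad z\in Z .
\]
\end{defn}

\begin{prop}
\label{prop:localised}
For every compact $C\subset Z$, the family $\til F$ defines an odd self-adjoint operator on the Hilbert $C(C,B)$-module $C(C,E)$. Furthermore:
\begin{enumerate}
\item \label{item:Fredholm}
$z\mapsto1-\til F(z)^2$ is a norm-continuous map into $\End_B^0(E)$;
\item \label{item:invariant}
for each $g\in G$, $z\mapsto g(\til F(z))-\til F(gz)$ is a norm-continuous map into $\End_B^0(E)$;
\item \label{item:constant}
if $z\in Z$ is such that $F(s,z)$ does not depend on $s$, then $\til F(z)-F(1,z)$ is compact.
\end{enumerate}
\end{prop}
\begin{proof}
We work on $\hat E:=C(C,E)$, whose compact operators are the norm-continuous maps $C\to\End_B^0(E)$.
The formula $W\psi:=(\chi_k\psi)_k$ defines an adjointable isometry $W\colon\hat E\to\bigoplus_k\hat E$.
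For any bounded sequence of adjointable operators $T_k$ on $\hat E$, we have the strictly convergent series
\begin{equation}
\label{eq:compression}
\sum_k\chi_kT_k\chi_k = W^*\Big(\bigoplus_kT_k\Big)W .
\end{equation}
Its norm is at most $\sup_k\|T_k\|$. So if $\|T_k\|\to0$, then the series converges in norm, and its sum is compact because each $\chi_k$ is compact.
Writing $\mathbf F:=\bigoplus_kF_k$, we see in particular that $\til F=W^*\mathbf FW$ is odd and self-adjoint.

The projection $\Pi:=WW^*$ is the tridiagonal matrix $(\chi_j\chi_k)_{j,k}$.
Hence $[\mathbf F,\Pi]$ is tridiagonal, with the compact entries
\[
F_j\chi_j\chi_k-\chi_j\chi_kF_k = (F_j-F_k)\chi_j\chi_k+[F_k,\chi_j\chi_k] , \qquad |j-k|\leq1 .
\]
These tend to zero in norm by Lemma \ref{lem:choices}, so $[\mathbf F,\Pi]$ is compact.
Since $(1-\Pi)\mathbf FW=[\mathbf F,\Pi]W$, we obtain
\[
1-\til F^2 = \sum_k\chi_k(1-F_k^2)\chi_k + W^*\mathbf F\,[\mathbf F,\Pi]\,W .
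\]
The series converges absolutely by Lemma \ref{lem:choices}\ref{item:quasi}, which proves \ref{item:Fredholm}.

Next, we write
\begin{align*}
g(\til F(z))-\til F(gz)
&= \sum_k\Big( g(\chi_k)g(F_k(z))g(\chi_k)-\chi_kg(F_k(z))\chi_k \Big) \\
&\quad+ \sum_k\chi_k\big( g(F_k(z))-F_k(gz) \big)\chi_k .
\end{align*}
The first series has compact terms, and it converges absolutely by Lemma \ref{lem:choices}\ref{item:quasi}.
The second is of the form \eqref{eq:compression} with $\|T_k\|\to0$, because $s_k\to\infty$. This proves \ref{item:invariant}.
In the situation of \ref{item:constant}, we have $\til F(z)-F_0(z)=\sum_k\chi_k[F_0(z),\chi_k]$, which is an absolutely convergent series of compact operators.
\end{proof}

\section{Almost equivariant compact maps}
\label{sec:maps}

We call a map $X\to X$ \emph{compact} if it is continuous and its image is relatively compact.

\subsection{A non-linear approximate unit}

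If closed balls in $X$ are compact, the following proposition is proved by projecting onto a large ball.
In general, we average approximate projections onto an increasing sequence of finite sets.
The distance from a given point to these sets can only drop a bounded number of times, and whenever it does not drop, inequality \eqref{eq:CN} forces the approximate projection to be almost unique.

\begin{prop}
\label{prop:approx_unit}
Let $X$ be a complete CAT(0) space, let $o\in X$, let $S$ be a finite set of bijective isometries of $X$, and let $L,\epsilon>0$.
Then there is a compact map $Q\colon X\to X$ such that
\begin{enumerate}
\item \label{item:radial} $d(o,Q(p))\leq d(o,p)+\epsilon$ for all $p\in X$;
\item \label{item:almost} $d(gQ(p),Q(gp))\leq\epsilon$ for all $g\in S$ and $p\in\bar B(o,L)$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $S=S^{-1}$ contains the identity.
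Put $L':=L+\max_{g\in S}d(o,go)$ and $\ell:=L'+1$.
It is enough to construct $Q$ on $\bar B(o,L')$, since we can then compose it with the nearest-point projection onto this ball.
Choose first $\lambda\in(0,\frac12]$ and then $M\in\N$ such that
\begin{equation}
\label{eq:parameters}
\ell\sqrt{6\lambda}+\frac{4\ell^3}{\lambda^2M} \leq \epsilon .
\end{equation}
We define finite sets by
\[
K_0:=\{o\} , \qquad K_{i+1}:=\big\{[y,y']_\lambda : y,y'\in SK_i\big\} ,
\]
and we note that $K_i\subset SK_i\subset K_{i+1}$.
For $p\in\bar B(o,L')$, the numbers $r_i(p):=d(p,K_i)^2$ decrease with $i$ and lie in $[0,L'^2]$.
Let $\nu_{i,p}$ be the probability measure on $K_i$ which gives to $y$ a weight proportional to
\[
\max\big\{0,\ r_i(p)+\lambda^2-d(p,y)^2\big\} .
\]
At least one of these numbers equals $\lambda^2$, so $\nu_{i,p}$ is well-defined and depends continuously on $p$. We set
\[
\nu_p := \frac1M\sum_{i=1}^M\nu_{i,p} , \qquad Q(p):=\bary(\nu_p) .
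\]
Then $Q$ is continuous, and its values lie in the compact set of barycentres of probability measures on $K_M$.

Call an index $i\in\{1,\ldots,M\}$ \emph{good} for $p$ if $r_{i-1}(p)-r_{i+1}(p)\leq\lambda^2$, and \emph{bad} otherwise.
These differences are non-negative and their sum is at most $2\ell^2$. Hence there are at most $2\ell^2/\lambda^2$ bad indices.
For every $i$, good or bad, a point $y\in\supp\nu_{i,p}$ satisfies
\begin{equation}
\label{eq:near}
d(p,y)^2 \leq r_{i-1}(p)+\lambda^2 \leq \ell^2 .
\end{equation}

To prove \ref{item:radial}, let $y\in\supp\nu_{i,p}$. Then $d(o,y)\leq2\ell$.
If $i$ is good, we apply \eqref{eq:CN} to the point $[y,o]_\lambda\in K_{i+1}$, and use $d(p,y)^2\leq r_{i+1}(p)+2\lambda^2$. This gives
\[
r_{i+1}(p) \leq r_{i+1}(p)+2\lambda^2+\lambda d(p,o)^2-\lambda(1-\lambda)d(o,y)^2 .
\]
Therefore $d(o,y)^2\leq d(o,p)^2+2\lambda+4\lambda\ell^2$, and so $d(o,y)\leq d(o,p)+\ell\sqrt{6\lambda}$.
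Averaging over the good and the bad indices, we find
\[
d(o,Q(p)) \leq \int d(o,y)\,d\nu_p(y) \leq d(o,p)+\ell\sqrt{6\lambda}+\frac{2\ell^2}{\lambda^2M}\cdot2\ell ,
\]
and \ref{item:radial} follows from \eqref{eq:parameters}.

To prove \ref{item:almost}, let $p\in\bar B(o,L)$ and $g\in S$, so that $gp\in\bar B(o,L')$.
Consider $y\in\supp\nu_{i,p}$ and $y'\in g^{-1}\supp\nu_{i,gp}$. Both points lie in $SK_i$.
Since $gK_{i-1}\subset K_i$, we have
\[
d(p,y')^2 = d(gp,gy')^2 \leq r_i(gp)+\lambda^2 \leq r_{i-1}(p)+\lambda^2 .
\]
Thus $y'$ also satisfies \eqref{eq:near}, and $d(y,y')\leq2\ell$.
Applying \eqref{eq:CN} to $[y,y']_\lambda\in K_{i+1}$ yields
\[
r_{i+1}(p) \leq r_{i-1}(p)+\lambda^2-\lambda(1-\lambda)d(y,y')^2 .
\]
If $i$ is good for $p$, it follows that $d(y,y')^2\leq4\lambda$.
We now use \eqref{eq:bar} with the coupling $\frac1M\sum_i\nu_{i,p}\times g^{-1}_*\nu_{i,gp}$, and obtain
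\[
d\big(Q(p),g^{-1}Q(gp)\big) \leq 2\sqrt\lambda+\frac{2\ell^2}{\lambda^2M}\cdot2\ell \leq \epsilon .
\qedhere
\]
\end{proof}

\subsection{Rescaled contractions}

From here until Section \ref{sec:dual_Dirac}, we work in the setting of Assumption \ref{ass:partition}.
We will only need to compare two maps near their approximate fixed points.

\begin{defn}
For compact maps $J,J'\colon X\to X$, we write
\[
\rho(J,J') := \sup\big\{ d(J(p),J'(p)) : d(p,J(p))\leq R \text{ or } d(p,J'(p))\leq R \big\} ,
\]
where an empty supremum is $0$.
\end{defn}

\begin{prop}
\label{prop:contractions}
There is a family of compact maps $J_{s,v,h}\colon X\to X$, indexed by $s\in[1,\infty)$, $v\in V$, and $h\in[0,1]$, such that:
\begin{enumerate}
\item $(s,h)\mapsto J_{s,v,h}$ is continuous for the uniform distance;
\item $J_{s,v,0}$ is the constant map with value $x_v$, and $J_{s,v,1}$ does not depend on $v$;
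\item \label{item:asymptotic}
for all $g\in G$ and $v\in V$, we have $\sup_h\rho(gJ_{s,v,h}g^{-1},J_{s,gv,h})\to0$ as $s\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $o\in X$, and an increasing sequence of finite sets $S_m$ exhausting $G$.
For each integer $m\geq1$, let $Q_m$ be given by Proposition \ref{prop:approx_unit} with $S=S_m$, $L=m^2$, and $\epsilon=1/m$.
For $s\in[m,m+1]$ we define
\[
Q_s(p):=[Q_m(p),Q_{m+1}(p)]_{s-m} , \qquad J_s(p):=[Q_s(p),o]_{1/s} , \qquad J_{s,v,h}(p):=[x_v,J_s(p)]_h .
\]
Thus $J_s$ is $Q_s$ followed by the geodesic contraction towards $o$ with speed $1/s$.
These maps are compact, and (1) and (2) are clear.
By \eqref{eq:convex}, we have $d(o,Q_s(p))\leq d(o,p)+1$ for all $p$, and
\begin{equation}
\label{eq:Qs}
d(gQ_s(q),Q_s(gq)) \leq \tfrac1m \qquad \text{for } g\in S_m \text{ and } q\in\bar B(o,m^2) .
\end{equation}
The first inequality implies that $d(o,J_{s,v,h}(p))\leq d(o,x_v)+(1-\frac1s)d(o,p)+1$. Consequently
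\begin{equation}
\label{eq:fixed_points}
d(p,J_{s,v,h}(p))\leq R \quad\Longrightarrow\quad d(o,p)\leq s\big(R+1+d(o,x_v)\big) .
\end{equation}

Now fix $g$ and $v$, and let $p=gq$ be a point which contributes to $\rho(gJ_{s,v,h}g^{-1},J_{s,gv,h})$.
Then $d(q,J_{s,v,h}(q))\leq R$ or $d(gq,J_{s,gv,h}(gq))\leq R$.
In either case, \eqref{eq:fixed_points} gives $d(o,q)\leq cs$, where
\[
c := R+1+d(o,x_v)+d(o,x_{gv})+d(o,go) .
\]
For large $s$ we have $cs\leq m^2$ and $g\in S_m$. Using \ref{P:equiv}, \eqref{eq:convex} and \eqref{eq:Qs}, we conclude that
\[
d\big(gJ_{s,v,h}(q),J_{s,gv,h}(gq)\big) \leq d\big(gJ_s(q),J_s(gq)\big) \leq \frac1m+\frac{d(go,o)}{s} .
\]
The right-hand side does not depend on $q$ or $h$, and it tends to zero as $s\to\infty$.
\end{proof}

\section{Fixed-point classes}
\label{sec:fixed}

\subsection{The algebra}

Consider the affine space and the Hilbert space
\[
Y := \Big\{t=(t_0,\ldots,t_n)\in\R^{n+1} : \sum_it_i=1\Big\} , \qquad \mH := \bigotimes_{i=0}^n\ell^2(V_i\sqcup\{*\}) .
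\]
The group $G$ acts trivially on $Y$, and it acts on $\mH$ by permuting the basis vectors, with $*$ fixed.
For a non-empty subset $I\subset\{0,\ldots,n\}$, write $V_I:=\prod_{i\in I}V_i$.
For $\sigma\in V_I$, let $e_\sigma$ be the projection onto the closed span of the basis vectors whose $i$-th entry is $\sigma_i$ for each $i\in I$. We define
\[
A_I := \bigoplus_{\sigma\in V_I}e_\sigma\Kc(\mH)e_\sigma \subset \Kc(\mH) .
\]
If $I\subset I'$, then $A_{I'}\subset A_I$.
For $t\in Y$, the set $I(t):=\{i:t_i\geq0\}$ is non-empty.

\begin{defn}[{cf.\ \cite{KS91,EM06}}]
We define the $G$-algebra
\[
A := \big\{a\in C_0(Y,\Kc(\mH)) : a(t)\in A_{I(t)} \text{ for all } t\in Y\big\} .
\]
\end{defn}

We will use the sets $Y_I:=\{t:I(t)=I\}$, whose closures are
\[
\overline{Y_I} = \{t\in Y : t_i\geq0 \text{ for } i\in I ,\ t_j\leq0 \text{ for } j\notin I\} .
\]

\begin{lem}
\label{lem:filtration}
There are invariant ideals $0=A^{(0)}\subset\cdots\subset A^{(N)}=A$ such that each quotient map $A^{(m)}\to A^{(m)}/A^{(m-1)}$ has an equivariant, completely positive, contractive section, and each of these quotients is a countable direct sum of algebras induced from stabilisers of points of $X$.
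\end{lem}
\begin{proof}
List the non-empty subsets $I_1,\ldots,I_N$ of $\{0,\ldots,n\}$ in order of non-decreasing cardinality.
The set $O_I:=\{t:I(t)\subset I\}$ is open, and $Y_I$ is closed in $O_I$.
Let $A^{(m)}$ consist of the elements of $A$ which vanish outside the open set
\[
O_{I_1}\cup\cdots\cup O_{I_m} = Y_{I_1}\sqcup\cdots\sqcup Y_{I_m} .
\]
With $I=I_m$, restriction to $Y_I$ gives a map $A^{(m)}\to C_0(Y_I)\otimes A_I$ with kernel $A^{(m-1)}$.
By the Choi-Effros theorem, the restriction $C_0(O_I)\to C_0(Y_I)$ has a completely positive, contractive section.
Its tensor product with the identity of $A_I$ is the required section, since $C_0(O_I)\otimes A_I\subset A^{(m)}$.

Decomposing $V_I$ into orbits, we see that $C_0(Y_I)\otimes A_I$ is a direct sum of algebras induced from the stabilisers $G_\sigma$ of elements $\sigma\in V_I$.
For any $i\in I$, the group $G_\sigma$ fixes the point $x_{\sigma_i}$, so the statement follows by induction in stages.
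\end{proof}

\subsection{The homomorphism associated to a compact map}

We first associate a $*$-homomorphism to each point of $X$. Put
\[
\kappa:=\frac1{4(n+1)} , \qquad \Omega := \Big\{w\in\R^{n+1} : \sum_iw_i=0 ,\ \max_i|w_i|<2\kappa\Big\} .
\]
Functions in $C_0(\Omega)$ are extended by zero to the hyperplane $\sum_iw_i=0$, and $G$ acts trivially on them.
By \ref{P:colour} and \ref{P:Lip}, the function $y_i:=\sum_{v\in V_i}f_v=\sup_{v\in V_i}f_v$ is $\Lambda$-Lipschitz.
Writing $\psi(r):=\min\{1,r/\kappa\}$, we define
\begin{align*}
\zeta(x) &:= \big(2y_i(x)-4\kappa\big)_{i=0}^n \in Y , \\
\xi_i(x) &:= \sqrt{1-\psi(y_i(x))}\,\delta_*+\sum_{v\in V_i}\sqrt{\psi(f_v(x))}\,\delta_v \in \ell^2(V_i\sqcup\{*\}) .
\end{align*}
The last sum has at most one non-zero term, so $\xi(x):=\bigotimes_i\xi_i(x)$ is a unit vector in $\mH$.
Let $P_x$ be the projection onto $\C\xi(x)$. For $\phi\in C_0(\Omega)$ and $t\in Y$ we set
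\[
\theta_x(\phi)(t) := \phi(t-\zeta(x))\,P_x .
\]

\begin{lem}
\label{lem:theta_x}
\leavevmode
\begin{enumerate}
\item Each $\theta_x$ is a $*$-homomorphism $C_0(\Omega)\to A$, and $g(\theta_x(\phi))=\theta_{gx}(\phi)$.
\item \label{item:support}
If $I\subset I(t)$, $\sigma\in V_I$, and $e_\sigma\theta_x(\phi)(t)\neq0$, then $f_{\sigma_i}(x)>\kappa$ for all $i\in I$.
\item \label{item:uniform}
For each $\phi$, the map $X\to A$, $x\mapsto\theta_x(\phi)$, is uniformly continuous.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $t-\zeta(x)\in\Omega$ and $i\in I(t)$.
Then $2y_i(x)-4\kappa>t_i-2\kappa\geq-2\kappa$, so $y_i(x)>\kappa$.
Hence there is a unique $v\in V_i$ with $f_v(x)>\kappa$, and $\xi_i(x)=\delta_v$.
This shows that $P_x\in A_{I(t)}$, and it proves \ref{item:support}. Equivariance follows from \ref{P:equiv}.

For $x,x'\in X$, the vector $\xi_i(x)-\xi_i(x')$ has at most three non-zero entries.
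Since $|\sqrt r-\sqrt{r'}|^2\leq|r-r'|$, we find that
\[
\|\xi_i(x)-\xi_i(x')\|^2 \leq 3\Lambda\kappa^{-1}d(x,x') .
\]
As $\zeta$ is Lipschitz and $\phi$ is uniformly continuous, \ref{item:uniform} follows.
\end{proof}

Next, we let the point $x$ depend on the block.
For $\sigma\in V_I$ and $t\in\overline{Y_I}$, we have $\sum_{i\in I}t_i\geq1$, and we define
\[
p(t,\sigma) := \bary\bigg(\frac{\sum_{i\in I}t_i\,\delta_{x_{\sigma_i}}}{\sum_{i\in I}t_i}\bigg) \in X .
\]
This point depends continuously on $t$, and $p(t,g\sigma)=gp(t,\sigma)$.

\begin{defn}
For a compact map $J\colon X\to X$ and $\phi\in C_0(\Omega)$, we define
\begin{equation}
\label{eq:theta_J}
\theta_J(\phi)(t) := \sum_{\sigma\in V_{I(t)}}e_\sigma\,\theta_{J(p(t,\sigma))}(\phi)(t) , \qquad t\in Y .
\end{equation}
\end{defn}

\begin{prop}
\label{prop:theta_J}
\leavevmode
\begin{enumerate}
\item \label{item:hom}
$\theta_J$ is a $*$-homomorphism $C_0(\Omega)\to A$. If $J$ is constant with value $x$, then $\theta_J=\theta_x$.
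\item \label{item:covariant}
We have $g(\theta_J(\phi))=\theta_{gJg^{-1}}(\phi)$.
\item \label{item:modulus}
For each $\phi$ and each $\epsilon>0$ there is an $\epsilon'>0$ such that, for all compact maps $J$ and $J'$, the inequality $\rho(J,J')\leq\epsilon'$ implies $\|\theta_J(\phi)-\theta_{J'}(\phi)\|\leq\epsilon$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V(J)$ be the set of those $v\in V$ for which $f_v>\kappa$ at some point of $J(X)$.
Cover $J(X)$ by finitely many balls of radius $\kappa/\Lambda$.
By \ref{P:Lip}, for each $v\in V(J)$ the function $f_v$ is non-zero at one of their centres. By \ref{P:colour}, it follows that $V(J)$ is finite.

For $t\in\overline{Y_I}$ we have $I\subset I(t)$, and we consider
\[
\Phi_I(t) := \sum_{\sigma\in V_I}e_\sigma\,\theta_{J(p(t,\sigma))}(\phi)(t) .
\]
By Lemma \ref{lem:theta_x}\ref{item:support}, only the finitely many $\sigma$ with entries in $V(J)$ contribute, so $\Phi_I$ is continuous on $\overline{Y_I}$.
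For $j\in I(t)\setminus I$ we have $t_j=0$, and hence $p(t,\sigma')=p(t,\sigma'|_I)$ for all $\sigma'\in V_{I(t)}$.
Moreover, for $a\in A_{I(t)}$ we have $e_\sigma a=\sum_{\sigma'|_I=\sigma}e_{\sigma'}a$.
Therefore $\Phi_I(t)=\theta_J(\phi)(t)$.
The finitely many closed sets $\overline{Y_I}$ cover $Y$, so $\theta_J(\phi)$ is continuous.
It has compact support because $\zeta(X)+\Omega$ is bounded, and it takes its value at $t$ in $A_{I(t)}$. Thus $\theta_J(\phi)\in A$.

The projections $e_\sigma$ in \eqref{eq:theta_J} are mutually orthogonal and commute with $A_{I(t)}$, and their sum acts as the identity on $A_{I(t)}$. This proves \ref{item:hom}.
Statement \ref{item:covariant} follows by substituting $g\sigma$ for $\sigma$.

Finally, $\|\theta_J(\phi)-\theta_{J'}(\phi)\|$ is the supremum, over $t\in Y$ and $\sigma\in V_{I(t)}$, of
\begin{equation}
\label{eq:block}
\big\|e_\sigma\big(\theta_{J(p)}(\phi)(t)-\theta_{J'(p)}(\phi)(t)\big)\big\| , \qquad p=p(t,\sigma) .
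\end{equation}
If $e_\sigma\theta_{J(p)}(\phi)(t)\neq0$, then Lemma \ref{lem:theta_x}\ref{item:support} and \ref{P:bounded} show that $d(J(p),x_{\sigma_i})\leq R$ for all $i\in I(t)$. By \eqref{eq:bar}, we then have $d(J(p),p)\leq R$.
The same applies to $J'$.
So either \eqref{eq:block} vanishes, or $d(J(p),J'(p))\leq\rho(J,J')$.
Statement \ref{item:modulus} now follows from Lemma \ref{lem:theta_x}\ref{item:uniform}.
\end{proof}

\subsection{Fredholm operators and the Dirac element}

Since $\Omega$ is a convex open set of even dimension, there is an invertible Bott class $\beta\in\KK(\C,C_0(\Omega))$.
Let $\HH$ be the graded Hilbert space $\ell^2\oplus\ell^2$, with the trivial $G$-action, and let $\Omega^+=\Omega\cup\{\infty\}$.
By the Atiyah-J\"anich theorem \cite[Appendix]{Ati67}, $\beta$ is the index of a norm-continuous family of Fredholm operators on $\Omega^+$ which is invertible at $\infty$.
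Applying a normalising function, we obtain a \emph{norm}-continuous map $b\colon\Omega^+\to\End_\C(\HH)$ into the odd self-adjoint contractions, such that $1-b(w)^2$ is compact, $b(\infty)^2=1$, and $(C_0(\Omega,\HH),b)$ represents $\beta$.

We view $b$ as an element of $C(\Omega^+)\otimes\End_\C(\HH)$. On the Hilbert $A$-module $E:=A\otimes\HH$, we define
\[
F_J := (\theta_J^+\otimes\mathrm{id})(b) ,
\]
where $\theta_J^+$ is the unital extension of $\theta_J$. If $J$ is constant with value $x$, we write $F_x$.

\begin{lem}
\label{lem:F_J}
The operator $F_J$ is an odd self-adjoint contraction, $1-F_J^2$ is compact, and $g(F_J)=F_{gJg^{-1}}$.
For each $\epsilon>0$ there is an $\epsilon'>0$ such that $\rho(J,J')\leq\epsilon'$ implies $\|F_J-F_{J'}\|\leq\epsilon$.
\end{lem}
\begin{proof}
Since $1-b^2\in C_0(\Omega)\otimes\Kc(\HH)$, we have $1-F_J^2\in A\otimes\Kc(\HH)=\End_A^0(E)$.
The element $b-b(\infty)$ is a norm limit of finite sums of elementary tensors in $C_0(\Omega)\otimes\End_\C(\HH)$. The remaining statements therefore follow from Proposition \ref{prop:theta_J}.
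\end{proof}

The algebra $A$ acts equivariantly and by compact operators on the Hilbert $C_0(Y)$-module $C_0(Y,\mH)$. This defines a class $D_0\in\KK^G(A,C_0(Y))$.
For $t'\in Y$, the map $\phi\mapsto\phi(\cdot-t')$ defines an invertible class $\iota\in\KK(C_0(\Omega),C_0(Y))$, which does not depend on $t'$.
We regard $\beta$ and $\iota$ as equivariant classes for the trivial action.

\begin{defn}
The \emph{Dirac element} is $D:=(\iota\circ\beta)^{-1}\circ D_0\in\KK^G(A,\C)$.
\end{defn}

\begin{lem}
\label{lem:index}
If a subgroup $H\subset G$ fixes $x\in X$, then $D\circ[E,F_x]=1$ in $\KK^H(\C,\C)$.
\end{lem}
\begin{proof}
The $*$-homomorphism $\theta_x$ is $H$-equivariant.
The class $[\theta_x]\circ\beta$ is represented by the restriction of $F_x$ to $A'\otimes\HH$, where $A'$ is the closed right ideal generated by $\theta_x(C_0(\Omega))$.
The algebra $\theta_x(C_0(\Omega))$ acts by compact operators on the Hilbert $C([0,1],A)$-module $\{a\in C([0,1],A):a(1)\in A'\}$.
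Tensoring this module with $\HH$ thus gives a homotopy, which shows that $[E,F_x]=[\theta_x]\circ\beta$.

The vector $\xi(x)$ is fixed by $H$.
On the submodule $C_0(Y)\xi(x)$ of $C_0(Y,\mH)$, the operator $\theta_x(\phi)$ is multiplication by $\phi(\cdot-\zeta(x))$, and on the orthogonal complement it is zero.
Hence $D_0\circ[\theta_x]=\iota$, and the statement follows.
\end{proof}

\section{The dual Dirac element}
\label{sec:dual_Dirac}

\begin{thm}
\label{thm:dual_Dirac}
Let $G$ be a countable group acting by isometries on a non-empty complete CAT(0) space $X$, and suppose that the action admits a uniform cover.
Then there exist a $G$-algebra $A$ and classes $D\in\KK^G(A,\C)$ and $\eta\in\KK^G(\C,A)$ such that:
\begin{enumerate}
\item $A$ has a finite filtration by invariant ideals, with equivariant, completely positive, contractive sections, whose successive quotients are countable direct sums of algebras induced from point stabilisers;
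\item \label{item:gamma}
the class $\gamma_X:=D\circ\eta$ restricts to $1\in\KK^H(\C,\C)$ for every subgroup $H\subset G$ which fixes a point of $X$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $X'$ be as in Lemma \ref{lem:partition}. A subgroup which fixes a point of $X$ also fixes its projection onto $X'$.
We may therefore replace $X$ by $X'$ and work under Assumption \ref{ass:partition}.
We take $A$, $E$ and $D$ from Section \ref{sec:fixed}, so that (1) is Lemma \ref{lem:filtration}.

Consider $Z:=V\times[0,1]$, where $V$ is discrete and $G$ acts trivially on $[0,1]$.
Using the maps from Proposition \ref{prop:contractions}, we define
\[
F(s,(v,h)) := F_{J_{s,v,h}} \in \End_A(E) .
\]
By Proposition \ref{prop:contractions} and Lemma \ref{lem:F_J}, this family satisfies Assumption \ref{ass:family}.
Let $\til F(v,h)$ be its localised representative.
The operator
\[
\til F := \til F(v,1) = \sum_{k=0}^\infty\chi_kF_{J_{s_k}}\chi_k
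\]
does not depend on $v$.
Hence Proposition \ref{prop:localised} shows that $1-\til F^2$ and $g(\til F)-\til F=g(\til F(v,1))-\til F(gv,1)$ are compact.
We obtain a class
\[
\eta := [E,\til F] \in \KK^G(\C,A) .
\]

Suppose that $H$ fixes $x\in X$, and choose $v\in V$ with $f_v(x)>0$.
By \ref{P:equiv} and \ref{P:colour}, the group $H$ fixes $v$, and therefore it fixes $x_v$.
Proposition \ref{prop:localised}, applied to $C=\{v\}\times[0,1]$, shows that $h\mapsto\til F(v,h)$ is a homotopy of $H$-equivariant Kasparov modules.
At $h=0$ we have $F(s,(v,0))=F_{x_v}$ for all $s$, so $\til F(v,0)$ is a compact perturbation of $F_{x_v}$.
Thus $\Res_H\eta=[E,F_{x_v}]$, and \ref{item:gamma} follows from Lemma \ref{lem:index}.
\end{proof}

\subsection{The combination theorem}

\begin{thm}
\label{thm:permanence}
Let $G$ be a countable group acting by isometries on a non-empty complete CAT(0) space $X$, and suppose that the action admits a uniform cover.
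\begin{enumerate}
\item \label{item:perm_gamma}
If the stabiliser of every point of $X$ has a $\gamma$-element, then $G$ has a $\gamma$-element.
\item \label{item:perm_BC}
If the stabiliser of every point of $X$ satisfies the Baum-Connes conjecture with coefficients, then $\mu_B$ is split injective for every $G$-algebra $B$.
\end{enumerate}
In both cases, $G$ satisfies the Novikov conjecture.
\end{thm}
\begin{proof}
Let $A$, $D$ and $\eta$ be given by Theorem \ref{thm:dual_Dirac}.
Every finite subgroup of $G$ fixes a point, so $\gamma_X$ is a weak equivalence.
By Theorem \ref{thm:MN}\ref{item:MN_ideals}, the morphism $1_\sP\otimes\gamma_X\in\KK^G(\sP,\sP)$ is invertible.

\ref{item:perm_gamma}
Let $H$ be a point stabiliser, and let $B'$ be an $H$-algebra. Theorem \ref{thm:MN} and Lemma \ref{lem:orthogonal}, applied to $H$, give
\[
\KK^G_*(\sN\otimes\Ind_H^GB',\sP) \cong \KK^H_*(\sN\otimes B',\sP) = 0 .
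\]
The extensions in the filtration of $A$ keep their sections after tensoring with $\sN$. Using Theorem \ref{thm:MN}\ref{item:MN_exact}, we conclude that $\KK^G_*(\sN\otimes A,\sP)=0$.
Hence composition with $\sD\otimes1_A$ is an isomorphism $\KK^G(A,\sP)\to\KK^G(\sP\otimes A,\sP)$.
So there is a class $\omega\in\KK^G(A,\sP)$ with $\omega\circ(\sD\otimes1_A)=1_\sP\otimes D$, and we compute
\[
\omega\circ\eta\circ\sD = \omega\circ(\sD\otimes1_A)\circ(1_\sP\otimes\eta) = 1_\sP\otimes\gamma_X .
\]
Therefore $(1_\sP\otimes\gamma_X)^{-1}\circ\omega\circ\eta$ is a left inverse of $\sD$.

\ref{item:perm_BC}
For a point stabiliser $H$ and an $H$-algebra $B'$, the hypothesis and Theorem \ref{thm:MN} give
\[
K_*\big((\sN\otimes\Ind_H^GB')\rtimes_rG\big) \cong K_*\big((\sN\otimes B')\rtimes_rH\big) = 0 .
\]
Using the filtration of $A\otimes B$, we find that $K_*((\sN\otimes A\otimes B)\rtimes_rG)=0$. This means that $\mu_{A\otimes B}$ is an isomorphism.
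By naturality of the assembly map,
\[
D_*\circ\mu_{A\otimes B}^{-1}\circ\eta_*\circ\mu_B = (\gamma_X)_* \quad\text{on } K_*^{\mathrm{top}}(G;B) .
\]
The right-hand side is induced by $1_\sP\otimes\gamma_X\otimes1_B$, so it is invertible. Hence $\mu_B$ has a left inverse.

The last statement follows from the injectivity of $\mu_\C$ \cite{Kas88,BCH94}.
\end{proof}

\subsection{Polyhedral complexes and complexes of groups}

\begin{coro}
\label{coro:complexes}
Let $G$ be a countable group acting on a CAT(0) polyhedral complex with finitely many shapes.
If the stabiliser of each cell has a $\gamma$-element, then so does $G$.
In particular, $\mu_B$ is then split injective for every $G$-algebra $B$, and $G$ satisfies the Novikov conjecture.
\end{coro}
\begin{proof}
The stabiliser of a point is a subgroup of the stabiliser of the open cell containing it, and hence it has a $\gamma$-element.
Now apply Lemma \ref{lem:polyhedral} and Theorem \ref{thm:permanence}\ref{item:perm_gamma}.
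\end{proof}

The hypothesis on the stabilisers is also necessary, since $\gamma$-elements pass to subgroups.
It holds whenever the stabilisers embed coarsely into a Hilbert space.
Already for free actions, we obtain a $\gamma$-element for the fundamental group of any countable, non-positively curved polyhedral complex with finitely many shapes, with no bound on the valence of its cells.

\begin{coro}
\label{coro:complexes_of_groups}
Let $G$ be the fundamental group of a non-positively curved complex of countable groups over a finite connected complex.
Then $G$ has a $\gamma$-element if and only if every local group has a $\gamma$-element.
\end{coro}
\begin{proof}
By \cite[Theorem III.$\mathcal{C}$.4.17]{BH99}, the complex of groups is developable, and its simply connected development is a CAT(0) polyhedral complex with finitely many shapes.
The countable group $G$ acts on it, the local groups embed in $G$, and every cell stabiliser is conjugate to a subgroup of a local group.
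The statement follows from Corollary \ref{coro:complexes}.
\end{proof}

\begin{remark}
The hypotheses on $X$ play separate roles.
The curvature condition provides the maps of Section \ref{sec:maps}, which exist in every complete CAT(0) space.
The uniform cover provides the uniform continuity in Lemma \ref{lem:theta_x}\ref{item:uniform}, and we make no claim about actions which do not admit such a cover.
In particular, our results do not contain those of \cite{Kas88,KS03} for arbitrary proper actions on manifolds and bolic spaces.
Nor do we claim that $\gamma_X=1$ in $\KK^G(\C,\C)$, or that the assembly map is surjective.
\end{remark}

\begin{thebibliography}{BGHN21}

\bibitem[Arv77]{Arv77}
W.~Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem[Ati67]{Ati67}
M.~F. Atiyah, \emph{$K$-theory}, Benjamin, New York, 1967.

\bibitem[BCH94]{BCH94}
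P.~Baum, A.~Connes, and N.~Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math., vol. 167, Amer. Math. Soc., 1994, pp.~240--291.

\bibitem[Bel05]{Bel05}
G.~C. Bell, \emph{Asymptotic properties of groups acting on complexes}, Proc. Amer. Math. Soc. \textbf{133} (2005), 387--396.

\bibitem[BGHN21]{BGHN21}
J.~Brodzki, E.~Guentner, N.~Higson, and S.~Nishikawa, \emph{On the Baum-Connes conjecture for groups acting on finite dimensional CAT(0) cubical spaces}, Int. Math. Res. Not. (2021).

\bibitem[BH99]{BH99}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss., vol. 319, Springer, 1999.

\bibitem[Dun20]{Dun20}
K.~van~den Dungen, \emph{Localisations of half-closed modules and the unbounded Kasparov product}, arXiv preprint, June 2020.

\bibitem[EM06]{EM06}
H.~Emerson and R.~Meyer, \emph{Euler characteristics and Gysin sequences for group actions on boundaries}, Math. Ann. \textbf{334} (2006), 853--904.

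\bibitem[EM09]{EM09}
H.~Emerson and R.~Meyer, \emph{Equivariant Lefschetz maps for simplicial complexes and smooth manifolds}, Math. Ann. \textbf{345} (2009), 599--630.

\bibitem[GHW05]{GHW05}
E.~Guentner, N.~Higson, and S.~Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{101} (2005), 243--268.

\bibitem[Hig89]{Hig89}
N.~Higson, \emph{$K$-homology and operators on non-compact manifolds}, unpublished preprint, 1989.

\bibitem[HK01]{HK01}
N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.

\bibitem[HR95]{HR95}
N.~Higson and J.~Roe, \emph{On the coarse Baum-Connes conjecture}, Novikov conjectures, index theorems and rigidity, Vol.~2, Cambridge University Press, 1995, pp.~227--254.

\bibitem[JV84]{JV84}
P.~Julg and A.~Valette, \emph{$K$-theoretic amenability for $SL_2(\mathbb{Q}_p)$, and the action on the associated tree}, J. Funct. Anal. \textbf{58} (1984), 194--215.

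\bibitem[Kas88]{Kas88}
G.~G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988), 147--201.

\bibitem[KS91]{KS91}
G.~G. Kasparov and G.~Skandalis, \emph{Groups acting on buildings, operator $K$-theory, and Novikov's conjecture}, $K$-Theory \textbf{4} (1991), 303--337.

\bibitem[KS03]{KS03}
G.~Kasparov and G.~Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. \textbf{158} (2003), 165--206.

\bibitem[Mar14]{Mar14}
A.~Martin, \emph{Non-positively curved complexes of groups and boundaries}, Geom. Topol. \textbf{18} (2014), 31--102.

\bibitem[MN06]{MN06}
R.~Meyer and R.~Nest, \emph{The Baum-Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

\bibitem[Ope26]{Ope26}
OpenAI, \emph{A torsion-free counterexample to reduced Baum-Connes injectivity}, preprint, September 2026, \texttt{github.com/openai/math}.

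\bibitem[Pim86]{Pim86}
M.~V. Pimsner, \emph{$KK$-groups of crossed products by groups acting on trees}, Invent. Math. \textbf{86} (1986), 603--634.

\bibitem[Stu03]{Stu03}
K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math., vol. 338, Amer. Math. Soc., 2003, pp.~357--390.

\bibitem[Tho99]{Tho99}
K.~Thomsen, \emph{Asymptotic homomorphisms and equivariant $KK$-theory}, J. Funct. Anal. \textbf{163} (1999), 324--343.

\bibitem[Tu99]{Tu99}
J.-L. Tu, \emph{The Baum-Connes conjecture and discrete group actions on trees}, $K$-Theory \textbf{17} (1999), 303--318.

\bibitem[Tu05]{Tu05}
J.-L. Tu, \emph{The gamma element for groups which admit a uniform embedding into Hilbert space}, Oper. Theory Adv. Appl., vol. 153, Birkh\"auser, 2005, pp.~271--286.

\bibitem[Val26]{Val26}
A.~Valette, \emph{The Baum-Connes conjecture: a concise course}, 2026, arXiv:2610.01802.

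\end{thebibliography}

\end{document}
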